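\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Tm}{\mathsf{T}}
\newcommand{\Lm}{\mathsf{L}}
\newcommand{\Nm}{\mathsf{N}}
\newcommand{\Em}{\mathsf{E}}

\title{Edit Distance with Affine Gaps Requires\\ Nearly Quadratically Many Quantum Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Can a quantum computer speed up the quadratic dynamic program for aligning two sequences? The known lower bounds stop at $n^{1.5}$, which is also the limit of the positive adversary method. We settle the question in the black-box model for edit distance with \textit{affine gap costs}, the variant commonly used in computational biology. If substitution costs are $O(\log^3 n)$-bit integers given by an oracle, then every quantum algorithm needs $n^{2-o(1)}$ queries. Thus the classical dynamic program is optimal up to a factor of $n^{o(1)}$.

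The main step shows that computing one distance in a weighted acyclic graph with $N$ edges requires $N^{1-o(1)}$ quantum queries, even when every path has only $N^{o(1)}$ edges. For weighted edit distance with linear gap costs, we prove a lower bound of $\Omega(n^{1.5+c})$ for an absolute constant $c>0$. All of these bounds are unconditional.
\end{abstract}

\section{Introduction}

An \textit{alignment} of two strings of length $n$ is a sequence of matched pairs of positions that increases strictly in both coordinates. A \textit{gap} is a maximal run of unmatched positions in one of the strings. Matching position $i$ to position $j$ costs $C(i,j)$, and a gap of length $r$ costs $g_0+g_1r$. The \textit{edit distance} is the smallest total cost of an alignment. The gap costs are called \textit{linear} if $g_0=0$ and \textit{affine} in general. In both cases dynamic programming finds the distance with $O(n^2)$ operations~\cite{gotoh}. Classically, the exponent is optimal under SETH, even for unit costs~\cite{bi}.

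Boroujeni, Ehsani, Ghodsi, HajiAghayi, and Seddighin~\cite{beghs} gave a truly subquadratic quantum algorithm that approximates the unit-cost distance within a constant factor. They observed that known quantum tools do not seem to accelerate the dynamic program itself, and asked for a non-trivial quantum lower bound. The approximation problem has since been solved classically. Constant factors~\cite{cdgks,an} were followed by approximation schemes~\cite{mr}, and a recent preprint gives one that runs in almost linear time~\cite{openai}.

The exact problem is much less understood. A quantum speedup is known when the distance is small~\cite{gjkt}. In general, the question has been studied in a black-box model, where the algorithm queries the local costs of the dynamic programming table. Ambainis \textit{et al.}~\cite{grid} proved a lower bound of $\Omega(n^{1.5-\epsilon})$ queries for paths in the directed grid. Buhrman, Patro, and Speelman~\cite{bps} proved a bound of $\Omega(n^{1.5})$ queries for a related path problem and derived a conditional time lower bound from it. To our knowledge, nothing stronger was known for weighted or affine costs.

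There is a reason why these bounds agree. An alignment reads at most $n$ of the $n^2$ costs, so the positive adversary method cannot prove more than $O(\sqrt{n\cdot n^2})$~\cite{ss,zhang}. Moreover, $n^{1.5}$ is the cost of Grover's search over $n$ paths of length $n$, which makes it a plausible upper bound as well.

We show that this is not the right exponent. With affine gaps the exponent is $2$, and with linear gaps and general substitution costs it is strictly above $1.5$. Our bounds count queries to the table $C$ and use large costs. They do not settle the time complexity of unit-cost edit distance on explicit strings.

We use the polynomial method~\cite{bbcmw} in its dual form, as bounded indistinguishability~\cite{bivw}. The closest argument in structure is that of Bun and Thaler~\cite{bt}, who repeatedly raise the approximate degree of a function while barely increasing its number of variables. Their bound and the $k$-sum bound of Belovs and \v{S}palek~\cite{bs} also pass the certificate barrier. The difficulty in our setting is that a dynamic program can only add and take minima. One ingredient, Lemma~\ref{hash}, adapts the polynomial arguments of Koiran, Nesme, and Portier~\cite{knp} and of Zhandry~\cite{zhandry}.

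\section{Our Results and Techniques}

We consider bounded-error quantum algorithms for the following problem.

\begin{center}
\framebox{\begin{minipage}{6in}
\textsf{Weighted Edit Distance}\\[0.15cm]
\textsf{Input}: a length $n$, integers $g_0,g_1\ge0$, and an oracle for the non-negative integer costs $C(i,j)$.\\[0.15cm]
\textsf{Output}: the smallest cost of an alignment.
\end{minipage}}
\end{center}

\noindent\textbf{Theorem \ref{main}} [restated]. \textit{Weighted edit distance with affine gaps and $O(\log^3n)$-bit costs requires $n^{2-o(1)}$ quantum queries.}

\medskip
\noindent\textbf{Theorem \ref{linear}} [restated]. \textit{For an absolute constant $c>0$, weighted edit distance with linear gaps and $O(\log n)$-bit costs requires $\Omega(n^{1.5+c})$ quantum queries.}

\subsection{Shortest Paths in Shallow Graphs}

A \textit{layered graph} has edges only from each layer to the next. The graph is known, and the input is a vector $y$ of integer vertex weights. Let $\dist(y)$ be the smallest weight of a path from the first layer to the last. In Section~\ref{shallow}, we construct a graph with $w^{o(1)}$ layers and $w^{1+o(1)}$ edges on which computing $\dist$ takes $w^{1-o(1)}$ queries.

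The basic gadget replaces a group of vertices, indexed by a high-dimensional box, with three layers. A path enters at $x$, may move to $x+a$ for any zero-one vector $a$, and then moves back. A random potential makes $a=s$ the only affordable choice, where $s$ is a secret shift. The same potential masks the original weight of $x$. A shortest path finds $s$ automatically, whereas an algorithm has to learn it. All vertices of the group use the same shift, so the gadget is only a constant factor wider than the group.

A linear potential would not hide $s$, since one quantum query reveals its gradient~\cite{jordan}. We therefore split the coordinates into $2t$ blocks and place them at very different scales, with random masks in between. Any $t$ weights then depend noticeably on the gradient at fewer than $t$ scales. At the other scales the algorithm faces a hidden shift problem. This shows that the gadget hides its contents from polynomials of degree $t$.

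An algorithm that has learned $s$ can read the whole group. To prevent this from helping, we split each weight into two random shares and group them in two different ways, so that few groups have few vertices in common. The transformation then multiplies the required degree by $t/5$, while the size grows by only $t^{o(1)}$. We repeat it until the degree is nearly the size of the graph.

\subsection{From Shallow Graphs to Alignments}

Affine gaps allow wires to cross. A horizontal and a vertical gap may pass through the same place, but switching between them opens one more gap. Hence we can draw the shallow graph in a table of side $w^{1+o(1)}$. There is also room to represent every bit of every weight as the parity of $w$ input bits, which multiplies the lower bound by $w$. Section~\ref{affine} gives the details. With linear gaps wires cannot cross, and Section~\ref{other} uses a weaker planar gadget.

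\section{Hiding from Polynomials}

All variables range over finite sets of integers that contain $0$. A \textit{polynomial of degree at most $t$} is a sum of \textit{terms}, each an arbitrary real function of at most $t$ variables. We write $\|p\|_\infty$ for its largest absolute value over all inputs. The acceptance probability of a quantum algorithm with $T$ queries is a polynomial of degree at most $2T$ with $\|p\|_\infty\le1$~\cite{bbcmw}.

For a signed measure $\nu$, let $\|\nu\|$ be its $\ell_1$ norm, and put
\[
\|\nu\|_{(t)}=\max\Big\{\Big|\int p\,d\nu\Big| : \deg p\le t,\ \|p\|_\infty\le1\Big\}.
\]
We write $\nu\equiv_t\nu'$ if the two measures have the same marginal on every set of at most $t$ variables. We often use that shifting the uniform distribution on $M$ consecutive integers by $a$ changes it by at most $2|a|/M$ in norm.

\begin{lemma}\label{dual}
Let $\nu$ be a signed measure on $N$ variables.
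\begin{enumerate}
\item[(i)] There is a measure $e\equiv_t\nu$ with $\|e\|=\|\nu\|_{(t)}$.
\item[(ii)] If each marginal of $\nu$ on at most $t$ variables has norm at most $\tau$, then $\|\nu\|_{(t)}\le(2N+1)^t\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the Hahn--Banach theorem. For (ii), let $x_S$ be $x$ with the variables outside $S$ set to zero. A polynomial of degree at most $t$ equals $\sum_{|S|\le t}p_S$, where $p_S(x)=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}p(x_{S'})$. Each $p_S$ depends only on $S$ and is bounded by $2^{|S|}\|p\|_\infty$.
\end{proof}

\begin{lemma}\label{compose}
Split the variables of $p$ into $m$ sets. Draw set $i$ independently from a distribution $\mu^i_{z_i}$, where $\|\mu^i_z-\mu^i_0\|_{(t)}\le\eta$ for all $i$ and $z$. Then $\E\,p$, as a function of $(z_1,\dots,z_m)$, is within $((1+\eta)^m-1)\|p\|_\infty$ of a sum with one summand for each term of $p$. The summand depends on $z_i$ only if the term has more than $t$ variables in set $i$.
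\end{lemma}
\begin{proof}
By Lemma~\ref{dual}(i), $\mu^i_z=\pi^i_z+e^i_z$ with $\pi^i_z\equiv_t\mu^i_0$ and $\|e^i_z\|\le\eta$. Integrate $p$ term by term against $\bigotimes_i\pi^i_{z_i}$. This measure is within $(1+\eta)^m-1$ of $\bigotimes_i\mu^i_{z_i}$.
\end{proof}

\section{Shortest Paths in Shallow Graphs}\label{shallow}

Throughout this section $w$ is sufficiently large, logarithms are binary, and
\[
t=\Big\lfloor\frac{(\log w)^{1/3}}{\log\log w}\Big\rfloor,\quad J=2t,\quad d=2t^3,\quad \Delta=d^d,\quad K=2^{t^5},\quad \lambda=\Big\lceil\frac{20\log w}{t^3}\Big\rceil.
\]
Note that $\Delta=w^{o(1)}$ and $\lambda=O((\log\log w)^3)$, while $K$ exceeds every fixed power of $w$.

\subsection{The Gadget}

Let $X=\{1,\dots,d\}^d$ and $X'=\{1,\dots,d+1\}^d$, so that $|X|=\Delta$ and $|X'|\le3\Delta$. The gadget has three layers, which are copies of $X$, $X'$, and $X$. An outer vertex $x$ is joined to a middle vertex $x'$ if $x'-x\in\{0,1\}^d$. We split the $d$ coordinates into $J$ \textit{blocks} of size $t^2$, and write $u^j$ for block $j$ of a vector $u$.

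The gadget stores a vector $z\in[-Z,Z]^X$ of integers, where $Z\ge1$. Put $M_j=K^{J+1-j}Z$ for $0\le j\le J$. Choose $s\in\{0,1\}^d$ uniformly, let $\sigma_i=2s_i-1$, and define
\[
F(u)=U_0+\sum_{j=1}^J\Big(4M_j\langle\sigma^j,u^j\rangle+U_j(u^1,\dots,u^j)\Big).
\]
Each \textit{mask} $U_j(\cdot)$ is uniform on $\{0,\dots,M_j-1\}$, independently for different $j$ and different arguments. Both outer copies of $x$ get weight $F(x)+z(x)$. The middle vertex $x'$ gets weight $-2F(x'-s)$. Let $\mu_z$ be the distribution of these weights.

\begin{lemma}\label{correct}
A path $x,x',x''$ through the gadget has weight $2z(x)$ if $x=x''=x'-s$. Otherwise its weight is at least $z(x)+z(x'')+KZ$.
\end{lemma}
\begin{proof}
Put $u=x'-s$. The weight is $z(x)+z(x'')+(F(x)-F(u))+(F(x'')-F(u))$. Each coordinate $x_i-u_i$ is either $0$ or $\sigma_i$. Hence $\langle\sigma^j,x^j-u^j\rangle$ is non-negative, and it is at least $1$ if $x^j\ne u^j$. Suppose that $x\ne u$, and let $j$ be the first block where they differ. The masks before $j$ cancel, so
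\[
F(x)-F(u)\ge4M_j-\sum_{i\ge j}M_i\ge M_J=KZ.
\]
The same argument applies to $x''$.
\end{proof}

\subsection{The Gadget Hides Its Contents}

We compare $\mu_z$ with modified distributions. A \textit{site} is an element of the disjoint union of $X$ and $X'$; the two outer copies of $x$ have the same site. A \textit{labeling} $\omega$ assigns a label $\omega(v)$ to each site $v$, and an integer \textit{tilt} of absolute value at most $d^2$ to each label. Given labelings $\omega_1,\dots,\omega_J$, define
\[
V(v)=U_0+\sum_{j=1}^J\Big(M_j\cdot\mathrm{tilt}_j(\omega_j(v))+U_j(\omega_1(v),\dots,\omega_j(v))\Big),
\]
with independent masks as before. Let $\mu_z[\omega_1,\dots,\omega_J]$ be the distribution of the weights $V(x)+z(x)$ and $-2V(x')$. We extend this notation multilinearly to signed measures on labelings. For each block $j$ we use three distributions on labelings.
\begin{itemize}
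\item In $\Tm$, the vector $s^j$ is uniform. Site $x$ has label $x^j$, and site $x'$ has label $x'^j-s^j$. The tilt of a label $u$ is $4\langle\sigma^j,u\rangle$.
\item In $\Lm$, the labels are as in $\Tm$ and all tilts are zero.
\item In $\Nm$, site $x$ has label $(x^j,0)$, site $x'$ has label $(x'^j,-1)$, and all tilts are zero.
\end{itemize}
The blocks of $s$ are independent, so $\mu_z=\mu_z[\Tm,\dots,\Tm]$. A labeling partitions any set of sites by equality of labels. The next lemma compares these partitions under $\Lm$ and $\Nm$.

\begin{lemma}\label{hash}
For each block there is a signed measure $\Em$ on labelings with zero tilts, such that $\|\Em\|\le2^{-t^2/3}$ and $\Em$ induces the same signed measure as $\Lm-\Nm$ on the partitions of every set of at most $t$ sites.
\end{lemma}
\begin{proof}
Take a prime $q$ with $d+2\le q\le2d+4$. For $k\ge1$, let $H$ be a uniform $k\times t^2$ matrix over $\mathbb F_q$. Label $x$ by $Hx^j$ and $x'$ by $Hx'^j-b$. Call the resulting distribution $\Lm_k$ when $b=Hs^j$, and $\Nm_k$ when $b$ is uniform and independent of $H$. Random linear maps form a universal hash family, and $s^j$ is uniform on $2^{t^2}$ values. The leftover hash lemma~\cite{ill}, applied to the pair $(H,b)$, gives
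\[
\|\Lm_k-\Nm_k\|\le\sqrt{q^k/2^{t^2}}.
\]

The labels of $\Lm_k$ and $\Nm_k$ are the images of those of $\Lm$ and $\Nm$ under a uniform linear map to $\mathbb F_q^k$. Fix a partition of at most $t$ sites, and fix $s^j$. The probability that the new label is constant on every part is $(q^{-k})^r$, where $r<t$ is the rank of the differences of old labels within parts. This is a polynomial in $q^{-k}$. Distinct old labels remain distinct modulo $q$, so its value at $0$ indicates whether the old label is constant on every part.

Average over $s^j$ and apply M\"obius inversion on the lattice of partitions. The probability of each induced partition under $\Lm_k$ is then a polynomial of degree less than $t$ in $q^{-k}$, whose value at $0$ is the probability under $\Lm$. The same holds for $\Nm_k$ and $\Nm$. By Lagrange interpolation we may take
\[
\Em=\sum_{k=1}^t c_k(\Lm_k-\Nm_k),\qquad c_k=\prod_{1\le i\le t,\ i\ne k}\frac1{1-q^{i-k}}.
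\]
We have $|c_k|\le\prod_{i\ge1}(1-2^{-i})^{-1}<4$. Thus $\|\Em\|\le4t\,q^{t/2}\,2^{-t^2/2}\le2^{-t^2/3}$.
\end{proof}

\begin{lemma}\label{hide}
For every $z\in[-Z,Z]^X$, we have $\|\mu_z-\mu_0\|_{(t)}\le2^{-t^3/4}$.
\end{lemma}
\begin{proof}
In each block write $\Tm=(\Tm-\Lm)+(\Lm-\Nm)+\Nm$. This expands $\mu_z$ and $\mu_0$ into $3^J$ products each. Since $J=2t$, every product falls into at least one of three cases.

\textit{Case 1: some factor is $\Nm$.} Expand the differences, which gives at most $2^J$ distributions. In each of them, the full sequence of labels of a site $x\in X$ belongs to no other site. Indeed, the factor $\Nm$ separates $x$ from $X'$, and the labels of $x$ determine all its coordinates. So $x$ has a private mask $U_J$, which absorbs $z(x)$. The products for $z$ and for $0$ differ by at most $2^J\cdot2\Delta/K$ in norm.

\textit{Case 2: at least $t$ factors are $\Tm-\Lm$.} Fix a set $S$ of at most $t$ sites. Expand the factors $\Lm-\Nm$ and fix $s$. All labels are now fixed, because $\Tm$ and $\Lm$ differ only in their tilts. Let $\mathcal P_j$ be the partition of $S$ by the first $j$ labels, with $\mathcal P_0$ trivial. These partitions refine one another, so $\mathcal P_j\ne\mathcal P_{j-1}$ for at most $t-1$ values of $j$.

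Hence some block $j$ has the factor $\Tm-\Lm$ and satisfies $\mathcal P_j=\mathcal P_{j-1}$. On each part of $\mathcal P_{j-1}$, the tilt of block $j$ adds a constant of absolute value at most $d^2M_j$ to $V$. The part has its own mask $U_{j-1}$, with range $KM_j$, which absorbs this constant. So removing the tilts of block $j$ changes the marginal on $S$ by at most $2td^2/K$, whatever the other tilts are. The marginal of the product therefore has norm at most $2^{J+1}td^2/K$. By Lemma~\ref{dual}(ii), its $\|\cdot\|_{(t)}$ norm is at most $(10\Delta+1)^t\,2^{J+1}td^2/K$.

\textit{Case 3: at least $t$ factors are $\Lm-\Nm$.} A labeling with zero tilts affects the marginal on $S$ only through the partition it induces on $S$. By Lemma~\ref{hash}, replacing $t$ of these factors by $\Em$ preserves all marginals on at most $t$ variables. The resulting measure has norm at most $2^t\cdot2^{-t^3/3}$.

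Since $\Delta^t=2^{O(t^4\log t)}$ and $K=2^{t^5}$, the last bound dominates. Summing over the products for $z$ and for $0$ gives at most $2\cdot9^t\cdot2^{t-t^3/3}\le2^{-t^3/4}$.
\end{proof}

\subsection{Bootstrapping}

We need two ways of grouping the vertices of a layer.

\begin{lemma}\label{expand}
Let $m$ be a multiple of $\Delta$. A set of size $m$ has two partitions into groups of size $\Delta$ such that, for every $u\le m/\Delta^4$, the union of any $u$ groups of the first and the union of any $u$ groups of the second share at most $5u$ elements.
\end{lemma}
\begin{proof}
Fix the first partition and choose the second uniformly. The probability of a violation for a given $u\ge1$ is at most
\[
\Big(\frac{em}{u}\Big)^{2u}\binom{u\Delta}{5u}\Big(\frac{u\Delta}{m}\Big)^{5u}\le\Big(e^2\Delta^{10}\frac{u^3}{m^3}\Big)^u\le\Big(\frac{e^2}{\Delta^2}\Big)^u.
\]
These bounds sum to less than $1$.
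\end{proof}

\begin{lemma}\label{step}
Let $G$ have $h$ layers with sizes in $[w,W]$, at most $w^2$ vertices, and a path through all layers. If $h=1$, assume that its size is a multiple of $\Delta$. Let $Y\ge1$ be an integer and $Y'=K^{J+4}Y$. There are a graph $G'$ with $6\lambda h$ layers of sizes in $[w,4W]$, and a randomized map from weights $y$ on $G$ bounded by $Y$ to weights $y'$ on $G'$ bounded by $Y'$, such that:
\begin{enumerate}
\item[(i)] always $\dist(y')=2\dist(y)$;
\item[(ii)] if $p$ has degree $D\le w/\Delta^4$, then $y\mapsto\E\,p(y')$ is within $\|p\|_\infty/w$ of a polynomial of degree at most $5D/t$.
\end{enumerate}
If all in-degrees and out-degrees of $G$ are at most $2^d$, the same holds for $G'$.
\end{lemma}
\begin{proof}
Pad each layer to a multiple of $\Delta$ with isolated vertices of weight zero, and take its two partitions from Lemma~\ref{expand}. Replace the layer with $2\lambda$ \textit{stages} in series. A stage has one gadget for each group, with the group identified with $X$. The first $\lambda$ stages use the first partition, and the others use the second. The exit copy of a vertex in one stage is joined to its entry copy in the next. The edges of $G$ enter the first stage and leave the last.

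For each vertex $v$, independently, write $y(v)=a(v)+b(v)$ with $a(v)$ uniform on $\{0,\dots,KY-1\}$. Split $a(v)$ into a sum of $\lambda$ shares, of which the first $\lambda-1$ are independent and uniform on $\{0,\dots,K^2Y-1\}$. Split $b(v)$ in the same way. Store the shares of $a(v)$ in the first $\lambda$ stages and those of $b(v)$ in the others. The gadgets are independent and use $Z=2\lambda K^2Y$. All weights, including those in the proof of Lemma~\ref{hide}, have absolute value at most $5M_0\le Y'$.

Consider a path of $G'$ that satisfies $x=x''=x'-s$ in every gadget. By Lemma~\ref{correct}, it corresponds to a path of $G$ and has twice its weight. Every path of $G$ arises in this way. Any other path has weight at least $KZ-4\lambda hZ>2hY$. This proves (i).

For (ii), fix a group, say of the first partition. Let $\nu_a$ be the joint distribution of its $\lambda$ gadgets, given the vector $a\in[-2KY,2KY]^X$ on the group. Lemmas~\ref{hide} and~\ref{dual}(i) give $\mu_z\equiv_t\mu_0+e_z$ with $\|e_z\|\le2^{-t^3/4}$. Hence
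\[
\nu_a\equiv_t\E_{z_1,\dots,z_\lambda}\bigotimes_{i=1}^\lambda(\mu_0+e_{z_i}),
\]
where the $z_i$ are the shares of $a$. Expand the product. The summand $\bigotimes_ie_{z_i}$ has norm at most $w^{-5}$. Every other summand has norm at most $1$ and depends on at most $\lambda-1$ shares. The joint distribution of these shares changes by at most $4\Delta/K$ when $a$ is replaced by $0$. Thus
\[
\|\nu_a-\nu_0\|_{(t)}\le2w^{-5}+2^\lambda\cdot4\Delta/K\le w^{-4}.
\]
By Lemma~\ref{compose}, the function $\E[p\mid a,b]$ is within $O(w^{-2})\|p\|_\infty$ of a sum of terms that each involve at most $D/t$ groups. By Lemma~\ref{expand}, applied in each layer, such a term involves both $a(v)$ and $b(v)$ for at most $5D/t$ vertices $v$.

Each of the two marginals of $(a(v),b(v))$ changes by at most $2/K$ when $y(v)$ is replaced by $0$. By Lemma~\ref{dual}(ii), we may apply Lemma~\ref{compose} to these pairs, with degree parameter $1$ and $\eta=10/K$. Each resulting summand depends on at most $5D/t$ weights $y(v)$. The total error is at most $\|p\|_\infty/w$.
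\end{proof}

\begin{theorem}\label{graph}
There is a layered graph with $w^{o(1)}$ layers and $w^{1+o(1)}$ vertices and edges, together with two distributions $\mathcal D_0,\mathcal D_1$ on $O(\log^3w)$-bit weights, such that $\dist=0$ on the support of $\mathcal D_0$, $\dist>0$ on the support of $\mathcal D_1$, and
\[
\|\mathcal D_0-\mathcal D_1\|_{(w/\Delta^4)}=o(1).
\]
In particular, computing $\dist$ requires $w^{1-o(1)}$ quantum queries.
\end{theorem}
\begin{proof}
Start with one layer whose size is a multiple of $\Delta$ in $[w,2w]$. Give all its vertices the same weight $b\in\{0,1\}$. Apply Lemma~\ref{step} $k$ times, where $k=O(\log w/\log\log w)$ is the least integer with $(t/5)^k>w$. Let $\mathcal D_b$ be the resulting distribution. Its distance is $2^kb$.

The graph has $(6\lambda)^k=w^{o(1)}$ layers of size at most $2\cdot4^kw$, and its degrees are at most $2^d=w^{o(1)}$. So the size condition of the lemma holds throughout. The weights have $O(kt^6)=O(\log^3w)$ bits.

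Let $p$ have degree at most $w/\Delta^4$ and $\|p\|_\infty\le1$. Apply part (ii) of the lemma to the $k$ steps in reverse order. Each step divides the degree by at least $t/5$ and multiplies the sup norm by at most $1+1/w$. We end with a polynomial of degree less than $1$, which is a constant. Hence $\E_{\mathcal D_0}p$ and $\E_{\mathcal D_1}p$ differ by $O(k/w)$.
\end{proof}

\section{Edit Distance with Affine Gaps}\label{affine}

A \textit{trellis} of size $N$ has vertices $(\tau,r)$ for $0\le\tau,r\le N$. We call $\tau$ the time and $r$ the track. Each edge goes from $(\tau,r)$ to $(\tau+1,r+\delta)$ for some $\delta\in\{-1,0,1\}$, and is either absent or has a non-negative weight. The source is $(0,0)$ and the sink is $(N,0)$. Two edges may cross without meeting.

\begin{lemma}\label{embed}
Suppose that the sink of a trellis is reachable, and that $g$ exceeds its distance from the source. There is an instance of weighted edit distance with $n=O(N)$ and $g_0=g_1=g$ whose value is this distance plus a known constant. Each cost $C(i,j)$ depends on at most one edge.
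\end{lemma}
\begin{proof}
The \textit{level} of a cell $(i,j)$ is $i+j$, and its \textit{offset} is $j-i$. We declare some cells \textit{usable} and give all others cost $5g$. Removing a matched pair adds two unmatched positions and at most two gaps, at a cost of at most $4g$. So an optimal alignment matches only usable cells.

The usable cells lie on $m=8N+1$ levels. Consecutive levels differ by $\ell+2$, where $\ell$ runs through
\[
1,\ 2,\ 8,\ 8,\ 8,\ 8,\ 2,\ 1
\]
once for each time step. The first level is even. We choose it and $n=O(N)$ so that all usable cells lie strictly inside the table. Between matched cells on consecutive levels there is at least one gap. There is exactly one if and only if their offsets differ by $\pm\ell$; call such a move \textit{legal}.

A time step spans nine levels, and shares the last with the next time step. On the first and ninth levels, the offsets $32r$ are usable and represent the vertices. At times $0$ and $N$ we keep only $r=0$. On the second and eighth levels, the offsets $32r\pm1$ are usable. Each edge from track $r$ to track $r+\delta$ has one usable cell on each of the five middle levels. The first has offset $32r+2\delta-1$, and the next four are obtained by adding
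\[
(8,8,8,8)\text{ if }\delta=1,\qquad(8,-8,8,-8)\text{ if }\delta=0,\qquad(-8,-8,-8,-8)\text{ if }\delta=-1.
\]
The first of these cells costs the weight of the edge. All other usable cells cost zero.

Two legal moves from offset $32r$ reach exactly the first cells of the edges that leave track $r$. On a middle level, the offset modulo $8$ determines $\delta$, and all usable offsets with the same $\delta$ agree modulo $32$. So a legal move by $\pm8$ must stay on the same edge. The last two moves lead to offset $32(r+\delta)$. Thus the legal chains through all $m$ levels correspond to the paths from source to sink.

An alignment with $m'\ge1$ usable cells has $2n-2m'$ unmatched positions. It has four gaps at the ends and at least $m'-1$ gaps in between. Its gap cost is therefore at least $g(2n-m'+3)$. The empty alignment costs $g(2n+2)$. Hence the legal chains through all levels have gap cost $g(2n-m+3)$, and every other alignment on usable cells has a gap cost larger by at least $g$.
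\end{proof}

\begin{theorem}\label{main}
Weighted edit distance with affine gaps and $O(\log^3n)$-bit costs requires $n^{2-o(1)}$ quantum queries.
\end{theorem}
\begin{proof}
Take the graph of Theorem~\ref{graph}. Add a common constant to all weights to make them non-negative; this shifts every path by the same amount. Write the weights in binary, and represent each binary digit as the parity of its own $w$ \textit{input bits}. We draw the graph in a trellis.

Each vertex of a layer gets two adjacent tracks, and a path enters on the first. To read an input bit, we include the two straight edges if the bit is $0$ and the two crossing edges if it is $1$. After $w$ steps, the track of the path records the parity. We then join both tracks to the first, charging the value of the binary digit on the edge from the second track. We repeat this for every digit. All other edges have weight zero.

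Between two layers we use fixed edges. With $E$ tracks, $O(E)$ steps suffice to apply any permutation by odd--even transpositions, to copy tracks to disjoint intervals of adjacent tracks, or to merge such intervals. So we copy each vertex once for each outgoing edge, permute the copies, and merge those with the same endpoint. The source and the sink are attached in the same way. The trellis has size $N=w^{1+o(1)}$, and each edge depends on at most one input bit. Apply Lemma~\ref{embed}, with $g$ larger than every possible path weight.

Suppose that an algorithm computes the edit distance with $T$ queries. Its probability of reporting the value that corresponds to $\dist=0$ is a polynomial of degree at most $2T$ in the input bits, bounded by $1$. Average it over all input bits with given parities. A term that misses one of the $w$ bits of a digit becomes independent of that digit. We obtain a bounded polynomial of degree at most $2T/w$ in the vertex weights, whose expectations under $\mathcal D_0$ and $\mathcal D_1$ differ by at least $1/3$. Theorem~\ref{graph} gives $T>w^2/(2\Delta^4)$.

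Lemma~\ref{embed} allows any larger table. So for every large $n$ we may take $w=n^{1-o(1)}$.
\end{proof}

\section{Other Gap Costs}\label{other}

With linear gaps we use series--parallel networks with vertex weights. The distances of two parallel copies will have leading digits that differ by one, in random order. As in Littlewood's card paradox~\cite{littlewood}, one copy alone almost never reveals which distance is smaller. This multiplies the degree by nearly $1.5$ when the width doubles, whereas Grover's search accounts for only $\sqrt2$.

Fix $\epsilon=10^{-4}$. A network \textit{hides $Q$ values below degree $D$} if it has distributions $\mu_0,\dots,\mu_{Q-1}$ on its weights, such that the distance under $\mu_v$ is a fixed constant plus $v$, and $|\E_{\mu_v}p-\E_{\mu_0}p|\le\epsilon\|p\|_\infty$ whenever $\deg p<D$.

\begin{lemma}\label{planar}
There are absolute constants $R$ and $A$ with the following property. Let $Q\ge2$, $Q'=R(R+1)Q$, and $\ell\ge A\log Q'$. Suppose that a network hides $Q'$ values below degree $D$. Put $\ell$ parallel pairs of copies of it in series, followed by one vertex with weight in $[0,2\ell Q']$. The result hides $Q$ values below degree $1.45\ell D$.
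\end{lemma}
\begin{proof}
Put $B=RQ$. In each pair, independently, draw $m$ uniformly from $\{0,\dots,R-1\}$, and draw $r,r'$ uniformly from $\{0,\dots,B-1\}$. Give the two copies the values $Bm+r$ and $B(m+1)+r'$ in random order, and draw their weights from the corresponding distributions. Let $S$ be the sum of the $\ell$ minima. To encode $v$, give the last vertex weight $z=\ell Q'+v-S$.

Let $p$ have degree less than $1.45\ell D$ and $\|p\|_\infty\le1$. Let $P_z$ be its expectation given the $2\ell$ values, with the last weight set to $z$. Put $\theta_0=\sqrt R/B$. We first prove that
\begin{equation}\label{corr}
\big|\E[P_z\,e^{i\theta S}]\big|\le0.999^\ell\qquad\text{for }\theta_0\le|\theta|\le\pi.
\end{equation}

Decompose the $L^2$ space of one pair orthogonally into grades $0$, $1$, and $2$. Grade $0$ consists of the constants, and grades $0$ and $1$ together are spanned by the functions of a single value. Let $a,b$ be the two values and $r_a,r_b$ their remainders modulo $B$. Put $\chi(r)=e^{i\theta r}-\E e^{i\theta r}$. Since $|\E e^{i\theta r}|\le\pi/\sqrt R$, the function $e^{i\theta\min(a,b)}$ is within $\pi/\sqrt R$ of
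\[
e^{i\theta Bm}\big(\mathbf 1[a<b]\,\chi(r_a)+\mathbf 1[b<a]\,\chi(r_b)\big).
\]
The first summand is orthogonal to every function that does not depend on $r_a$. Its projection on grades at most $1$ is therefore its conditional expectation given $a$. Unless $\lfloor a/B\rfloor\in\{0,R\}$, we have $\Pr[a<b\mid a]=1/2$. So this projection has squared norm at most $1/4+1/R$. The same holds for the second summand, and the two projections are orthogonal.

Let $\Gamma\in\{0,1,2\}$ be distributed according to the squared norms of the three components of $e^{i\theta\min(a,b)}$. We have shown that $\Pr[\Gamma=0]=O(1/R)$ and $\Pr[\Gamma\le1]\le1/2+O(R^{-1/2})$. For large $R$,
\[
\E\,0.8^{\Gamma}\le0.72+O(R^{-1/2})\le0.996\cdot0.8^{1.45}.
\]
Grades add over independent pairs, and a polynomial of degree $u$ in the values has total grade at most $u$. By Markov's inequality and Cauchy--Schwarz, its inner product with $e^{i\theta S}$ is at most its sup norm times $0.8^{-(u-1.45\ell)/2}\,0.998^\ell$.

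Now write $\mu_a=\pi_a+e_a$ as in Lemma~\ref{compose}, and expand $P_z$ according to the set $I$ of copies that use $e_a$. The summand for $I$ has degree at most $|I|+1.45\ell$ in the values, and sup norm at most $\epsilon^{|I|}(1+\epsilon)^{2\ell-|I|}$. Summing over $I$ gives $(1+3\epsilon)^{2\ell}\,0.998^\ell$, which proves \eqref{corr}.

Fix a Schwartz function $\psi$ whose Fourier transform takes values in $[0,1]$, equals $1$ on $[-1,1]$, and vanishes outside $[-2,2]$. Define $\phi(u)=\theta_0\psi(\theta_0u)$ on the integers, and let $\delta$ be the indicator of zero. The expectation of $p$ when we encode $v$ is
\[
\sum_z\E\big[P_z\,\delta(S+z-\ell Q'-v)\big].
\]
Split $\delta=\phi+(\delta-\phi)$. The total variation of $\phi$ is $O(\theta_0)$, so its contribution changes by $O(Q\theta_0)=O(R^{-1/2})$ as $v$ varies. By Poisson summation, the Fourier transform of $\delta-\phi$ is bounded by $1$ and vanishes on $[-\theta_0,\theta_0]$. By \eqref{corr}, its contribution is at most $(2\ell Q'+1)\,0.999^\ell$. Both bounds are below $\epsilon/3$ if $R$ and $A$ are large enough.
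\end{proof}

We also use two facts about the adversary bound $\mathrm{Adv}$ of partial Boolean functions. It equals the quantum query complexity up to a constant factor~\cite{reichardt}, and $\mathrm{Adv}(f\circ g)=\mathrm{Adv}(f)\,\mathrm{Adv}(g)$~\cite{hls,kimmel}.

\begin{theorem}\label{linear}
For an absolute constant $c>0$, weighted edit distance with linear gaps and $O(\log n)$-bit costs requires $\Omega(n^{1.5+c})$ quantum queries.
\end{theorem}
\begin{proof}
A single vertex hides $Q_0=2(R(R+1))^k$ values below degree $1$. Apply Lemma~\ref{planar} $k$ times with $\ell=\lceil A\log Q_0\rceil$. The resulting network hides two values below degree $(1.45\ell)^k$. Replace each vertex by the same number $O(k)$ of vertices in series, one for each binary digit of its weight. The hidden value is then a partial Boolean function $f$ of these digits, and $\mathrm{Adv}(f)=\Omega((1.45\ell)^k)$.

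We build a network for the $h$-fold composition of $f$ by induction. Replace each vertex for a digit of value $2^i$ with the previous network, scaled by $2^i$. Every path meets the same number of digits of each value, so the additive constants shift all paths equally. The weights have $O(kh)$ bits.

Draw the networks in the lattice where each step changes the offset by $\pm1$. Series composition concatenates drawings. Parallel composition stacks them with a small separation and joins their ends by diagonal paths. If the previous drawing is at least as long as it is wide, one round of composition multiplies our bound on the width by $\omega=O(2^k)$ and our bound on the length by $\Lambda=O(k\ell^k)$, where $\Lambda\ge\omega$. All implied constants are absolute. Since $1.45>\sqrt2$, we can fix $k$ so that $\mathrm{Adv}(f)\ge2\Lambda\sqrt\omega$.

Put $\lceil(\Lambda/\omega)^h\rceil$ copies of the $h$-fold network in parallel. The drawing has side $O(\Lambda^h)$, and its distance determines the AND of their values. Computing this takes
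\[
\Omega\big((2\Lambda\sqrt\omega)^h(\Lambda/\omega)^{h/2}\big)=\Omega\big(2^h\Lambda^{1.5h}\big)
\]
queries.

Finally, place consecutive layers of the drawing on levels $i+j$ that differ by $3$, in a table with $n=O(\Lambda^h)$. Matched cells on consecutive levels must then differ in offset by $\pm1$. Let $g_0=0$, and let $g_1$ exceed every path weight. The cells of the drawing cost their weights, and all others cost $3g_1$. An optimal alignment uses only cells of the drawing, one on each level, so it follows a shortest path. This proves the theorem with $c=1/\log\Lambda$.
\end{proof}

\section{Conclusion and Open Problems}

A two-dimensional dynamic program can have certificates of linear size and still admit no polynomial quantum speedup. In particular, a truly subquadratic quantum algorithm for alignment must use more than the recurrence for affine gaps. It could use the planarity that comes with linear gaps, small costs, or the way the costs are generated from the strings. Three questions remain.
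\begin{itemize}
\item \textit{What is the exponent for linear gaps?} The constant in Theorem~\ref{linear} is very small, and the proof of Theorem~\ref{main} needs crossings.
\item \textit{Does Theorem~\ref{main} hold for costs of constant size?} Our gadget relies on many widely separated scales.
\item \textit{Can the query bound be turned into a conditional time bound for explicit strings over a small alphabet, as in~\cite{bps}?}
\end{itemize}

\end{document}
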